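\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Matrix models with rough weights: universality of fluctuations and the phase transition at $\beta=2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $\beta$ matrix models whose weight is multiplied by an arbitrary measurable $n$-dependent factor $e^{h_n}$ with $\sup|h_n|=o(\log n)$. For every $\beta<2$, in particular for orthogonal models, we prove that linear eigenvalue statistics obey the central limit theorem with the universal variance. Multi interval supports are allowed, with the usual condition on the test function. On the circle we show that this stability holds if and only if $\beta<2$. The same method proves the Schmid--Bulgadaev prediction for the Gaussian chain with inverse square interaction in a cosine potential, and for the discrete Gaussian chain. For any strength of the potential the chain is localized if $\beta>2$, and it has the fluctuations of the free chain if $\beta<2$.
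\end{abstract}

\section{Introduction and main results}\label{s:1}

The subject of this paper is the family of eigenvalue distributions
\begin{equation}\label{model}
p_{n,\beta}(\lambda_1,\dots,\lambda_n)=Q_{n,\beta}^{-1}\prod_{i=1}^n e^{-n\beta V(\lambda_i)/2+h_n(\lambda_i)}\prod_{i<j}|\lambda_i-\lambda_j|^\beta .
\end{equation}
Here $V$ is the potential, and $h_n$ is a bounded Borel function which may depend on $n$ in any way. The values $\beta=1,2,4$ give orthogonal, unitary and symplectic matrix models. Linear eigenvalue statistics and their fluctuations are denoted by
\[
\cN[\varphi]=\sum_{i=1}^n\varphi(\lambda_i),\qquad \cN^\circ[\varphi]=\cN[\varphi]-\E\,\cN[\varphi].
\]
The equilibrium density $\rho$ of $V$ and its support $\sigma$ are characterized by
\begin{equation}\label{v}
v(\lambda):=2\int\log|\lambda-\mu|\rho(\mu)d\mu-V(\lambda)\le v^*,\quad\hbox{with equality on }\sigma .
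\end{equation}

For $h_n=0$ the fluctuations are well understood. Johansson \cite{Jo} proved the central limit theorem for one interval supports. Shcherbina \cite{S11} proved that for $\beta=1,4$ the variance stays bounded for multi interval supports too. The limiting laws in the multi interval case were found for all $\beta$ in \cite{S13,BG}. Potentials of finite smoothness were treated in \cite{BLS,LLW}, and for $\beta=2$ there is an approach through Jacobi matrices \cite{Pa,BD}. In these results $\beta$ enters the Gaussian part of the variance only as the factor $2/\beta$, and a fixed smooth $h$ does not change this part.

It is natural to ask whether this universality is a property of the interaction alone, or also depends on the smoothness of the weight. The proofs for general $\beta$ in the papers above use the loop equation or a change of variables, and both differentiate the weight. They give nothing if $h_n$ varies on the scale $n^{-1}$, where the eigenvalues can lock into the maxima of the weight. For $\beta=2$ such a weight does change the answer: on the unit circle the weight $1+g\cos n\theta$ gives the trace the variance $1-g^2/4$ instead of $1$ (see (\ref{ck}) below). We show that this cannot happen for $\beta<2$. Our conditions are the following.

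\medskip\noindent\textbf{Condition C1.} \textit{$V$ is locally Lipschitz, and $V(\lambda)\ge2(1+\epsilon)\log|\lambda|$ for some $\epsilon>0$ and large $|\lambda|$. The equilibrium measure has a bounded density $\rho$, positive almost everywhere on its support $\sigma=\bigcup_{\alpha=1}^q[E_{2\alpha-1},E_{2\alpha}]$. The inequality in (\ref{v}) is strict outside $\sigma$.}

\medskip\noindent\textbf{Condition C2.} \textit{$\sup|h_n|=o(\log n)$.}

\medskip
Put $X(z)=\prod_{\alpha=1}^{2q}(z-E_\alpha)$, take the branch $X^{1/2}(z)\sim z^q$, and write $X_+^{1/2}(\lambda)=X^{1/2}(\lambda+i0)$. For a real $\varphi\in C_0^\infty(\R)$ define
\begin{equation}\label{psi}
R(\lambda)=\frac1{\pi i}\int_\sigma\frac{\varphi(\mu)-\varphi(\lambda)}{\mu-\lambda}\frac{d\mu}{X_+^{1/2}(\mu)},\qquad \psi_\varphi=R\,\Im X_+^{1/2}.
\end{equation}
On the line and on the unit circle $\T$ we use the conformally invariant seminorm
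\[
\|f\|^2=\frac1{4\pi^2}\iint\Big|\frac{f(x)-f(y)}{x-y}\Big|^2|dx||dy| .
\]

\begin{theorem}\label{t:1}
Let $0<\beta<2$ and let C1--C2 hold. Let a real $\varphi\in C_0^\infty(\R)$ satisfy
\begin{equation}\label{per}
\int_\sigma\frac{\varphi(\lambda)\lambda^j}{X_+^{1/2}(\lambda)}d\lambda=0,\qquad 0\le j\le q-2 .
\end{equation}
Then for all real $t$
\[
\lim_{n\to\infty}\log\E\, e^{t\cN^\circ[\varphi]}=t^2\|\psi_\varphi\|^2/\beta .
\]
\end{theorem}

\begin{remark}
For $q=1$ condition (\ref{per}) is empty. If $\sigma=[-2,2]$ and $\varphi(2\cos\theta)=\sum\varphi_m\cos m\theta$, the limiting variance is the usual $(2\beta)^{-1}\sum m\varphi_m^2$. For $q>1$ the condition removes the contribution of the numbers of eigenvalues near the separate intervals. It is needed already for $h_n=0$ \cite{Pa,S13}.
\end{remark}

The next theorem shows that $\beta=2$ is the exact threshold.

\begin{theorem}\label{t:2}
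Consider $n$ points on $\T$ with the density proportional to $\prod_ie^{h_n(x_i)}\prod_{i<j}|x_i-x_j|^\beta$.

\noindent(i) If $0<\beta<2$ and C2 holds, then $\log\E\,e^{\cN^\circ[f]}\to\|f\|^2/\beta$ for every real $f\in C^\infty(\T)$.

\noindent(ii) If $\beta\ge2$, there exist $h_n$ satisfying C2, invariant under the rotation by $2\pi/n$, such that $\cN^\circ[f]\to0$ in probability for every $f\in C^\infty(\T)$.
\end{theorem}

The same threshold occurs in a well known problem of statistical mechanics, and our method solves that problem on both sides of $\beta=2$. Let $\hat\cA$ be a bounded even function on $[-\pi,\pi]$ with
\begin{equation}\label{symb}
\hat\cA(k)\ge c|k|\quad(c>0),\qquad \hat\cA(k)=\pi\beta|k|+O(k^2).
\end{equation}
Let $\cA$ be the circulant matrix on $\Z/N\Z$ with eigenvalues $\hat\cA(2\pi m/N)$, $-N/2<m\le N/2$. Consider $u\in\R^N$, taken modulo a common integer shift, with the density proportional to
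\begin{equation}\label{chain}
\exp\Big\{-\frac12(u,\cA u)+g\sum_j\cos2\pi u_j\Big\},\qquad 0<g\le\infty .
\end{equation}
The value $g=\infty$ means that $u\in\Z^N$.

For $\hat\cA(k)=\pi\beta|k|+Mk^2$ this is the time-discretized action of a dissipative quantum particle in a periodic potential, or of a shunted Josephson junction, with the dissipation parameter $\beta/2$. Schmid \cite{Sc} and Bulgadaev \cite{Bu} predicted a localization transition at $\beta=2$, independently of $g$. See also \cite{KF}, and \cite{Mu} for a recent experimental challenge to the prediction. For $g=\infty$ and $\hat\cA(k)=\pi\beta|k|-\beta k^2/2$ we get the periodic discrete Gaussian chain with the energy $\frac\beta2\sum_{i<j}(u_i-u_j)^2/(i-j)^2$, studied numerically in \cite{SH}.

For the discrete chain, Kjaer and Hilhorst \cite{KH} found a self-dual choice of inverse square couplings, with logarithmic fluctuations at the self-dual point. Fr\"ohlich and Zegarlinski \cite{FZ} proved localization at sufficiently low temperature. Garban \cite{Ga} proved, for certain couplings and sufficiently high temperature, that the integer constraint is invisible on large scales. To our knowledge, neither of these two properties had been proved up to the critical point.

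\begin{theorem}\label{t:3}
Assume (\ref{symb}) and fix $g\in(0,\infty]$. The following bounds are uniform in even $N$ and $1\le j\le N/2$.

\noindent(i) If $\beta<2$, then
\[
\E(u_j-u_0)^2=\frac{2}{\pi^2\beta}\log j+O(1).
\]
Moreover, for any real trigonometric polynomial $f$ with zero mean, $N^{-1}\sum_jf(e^{2\pi ij/N})u_j$ has the same Gaussian limit as for $g=0$.

\noindent(ii) If $\beta>2$, then $\E(u_j-u_0)^2=O(1)$.
\end{theorem}

The results for $\beta<2$ have a common source. In this range a log-gas is a mixture of unitary ensembles whose weights contain a logarithmically correlated Gaussian field. For any unitary ensemble, minus the logarithm of the normalized variance of the trace of the resolvent is a subharmonic function $S(z)$. Our main inequality (Proposition \ref{p:1}) says that in the Gaussian field the mean hyperbolic Laplacian of $S$ dominates the deficit of this variance. Hence each scale with a non-universal variance adds a fixed amount to $S$ on the microscopic scale. But there $S$ is small compared with the number of scales, because a single particle can move. Theorem \ref{t:3}(ii) follows from the same argument by duality.

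The inequality may be viewed as a rigorous counterpart of the renormalization equation for the transmission coefficient in \cite{MYG}. Its proof uses the equations of the Schur flow \cite{Go}. We also borrow the notion of reflectionless limits from spectral theory \cite{Re}, and the log-concavity of powers of determinantal measures from \cite{ALOV,BH}. Lorentzian polynomials were recently applied to the Gaussian $\beta$ ensemble in \cite{Zh}. Theorem \ref{t:2}(ii) is proved by a contour argument of the Fr\"ohlich--Spencer type \cite{FS}.

Section \ref{s:2} contains the results on unitary ensembles. Theorems \ref{t:1} and \ref{t:2}(i) are proved in Section \ref{s:3}, and Theorem \ref{t:3} in Section \ref{s:4}. One local bound used in Section \ref{s:3}, and Theorem \ref{t:2}(ii), are proved in Section \ref{s:5}. The letters $C,c$ denote positive constants independent of $n$ and $N$.

\section{Unitary ensembles in a Gaussian field}\label{s:2}

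Let $\D$ be the open unit disc. For functions on $\T$ with Fourier coefficients $\hat f_m$ put
\[
\langle f,g\rangle=\sum_{m\in\Z}|m|\hat f_m\overline{\hat g_m},\qquad |f|_*=\sum_{m\in\Z}|m||\hat f_m| ,
\]
so that $\|f\|^2=\langle f,f\rangle$. The conjugate function $\tilde f$ has the coefficients $-i\,\mathrm{sgn}(m)\hat f_m$. For an open set $O\subset\T$ let $W(O)$ be the space of functions $\tilde\psi+\mathrm{const}$ with real $\psi\in C_0^\infty(O)$. For a finite set $\cX$ we write $\Delta(\cX)=\prod_{\{x,y\}\subset\cX}|x-y|$. Covariances are bilinear, and $\Var Z=\E|Z-\E Z|^2$.

In this section $\nu$ is a measure on $\T$ supported on finitely many points, more than $n$ in number. The $\nu$-ensemble is the random $n$-point set $\cX$ with the probabilities $D_n(\nu)^{-1}\Delta(\cX)^2\prod_{x\in\cX}\nu(\{x\})$. Here $D_n(\nu)$ is the Toeplitz determinant of $\nu$. If $P_n$ is the projection in $L_2(\nu)$ on the polynomials of degree less than $n$, then
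\begin{equation}\label{cov}
\Cov(\cN[f],\cN[g])=\mathrm{Tr}\,P_nf(1-P_n)gP_n .
\end{equation}
Put $p_m=\cN[x^m]$. The operator $(1-P_n)x^mP_n$ is a contraction of rank at most $m$. Hence
\begin{equation}\label{apr}
\Var p_m\le m,\qquad\Var\cN[f]\le|f|_*^2 .
\end{equation}
Define $G(z)=\cN[(x-z)^{-1}]$ and, for $z\in\D$,
\[
T(z)=(1-|z|^2)^2\Var G(z),\qquad\delta(z)=1-T(z),\qquad S(z)=-\log T(z).
\]

\begin{lemma}\label{l:1}
There are finite Blaschke products $A,B$ with $A(0)=0$ such that for $z,w\notin\T$
\begin{equation}\label{AB}
\Cov(G(z),G(w))=\frac{(A(z)-A(w))(B(z)-B(w))}{(z-w)^2(1-A(z)B(z))(1-A(w)B(w))}.
\end{equation}
In $\D$ we have $\delta=|\bar A-B|^2/|1-AB|^2$. The function $S$ is nonnegative and $2$-Lipschitz in the hyperbolic metric $2|dz|/(1-|z|^2)$.
\end{lemma}

\textit{Proof.} Map $\D$ on the upper half-plane so that no atom goes to infinity. The ensemble becomes an orthogonal polynomial ensemble on $\R$ with a finite Jacobi matrix $J$. Both $\Cov(G(z),G(w))dzdw$ and $(z-w)^{-2}dzdw$ are invariant under this map.

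Split $J$ after the $n$th row into the blocks $J_-,J_+$, coupled by an entry $\kappa>0$ between the basis vectors $e_-,e_+$. Put $\chi_\pm(z)=(J_\pm-z)^{-1}e_\pm$ and $m_\pm=\kappa\,e_\pm^T\chi_\pm$. The off-diagonal block of $(J-z)^{-1}$ is $-\kappa\chi_-\chi_+^T/(1-m_-m_+)$, and
\[
\kappa\chi_\pm(z)^T\chi_\pm(w)=\frac{m_\pm(z)-m_\pm(w)}{z-w}.
\]
So (\ref{cov}) gives (\ref{AB}) with $m_-,m_+$ in place of $A,B$. Apart from $(z-w)^{-2}$, this is a cross-ratio of the values of $m_-$ and $1/m_+$ at $z$ and $w$. These two real rational functions map the upper half-plane into the upper and the lower half-plane respectively. A common M\"obius transformation turns them into $A$ and $1/B$.

Taking $w=1/\bar z$, we get $T=(1-|A|^2)(1-|B|^2)/|1-AB|^2$ and the formula for $\delta$. Thus $S=2\log\cosh(d/2)$, where $d$ is the hyperbolic distance between $\bar A(z)$ and $B(z)$. The Schwarz--Pick lemma gives the last assertion. $\square$

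\medskip
The next lemma passes from small scales to the global scale.

\begin{lemma}\label{l:2}
Let $I$ be a closed arc or $\T$. Consider a sequence of $\nu$-ensembles and radii $\varrho_j\to1$ such that $\int_I\delta_j(\varrho_jx)|dx|\to0$. Then $\Cov_j(\cN[f],\cN[g])\to\langle f,g\rangle$ for $f\in W(\mathrm{int}\,I)$ and real $g\in C^\infty(\T)$.
\end{lemma}

\textit{Proof.} Passing to a subsequence, assume that all covariances converge (see (\ref{apr})), and that $A_j\to A$, $B_j\to B$ locally uniformly in $\D$. Then $|AB|\le|z|$. The function $\bar A_j-B_j$ is harmonic, and its modulus is at most $2\delta_j^{1/2}\le2$. By the Poisson formula on $|z|=\varrho_j$, $|\bar A-B|$ is at most twice the harmonic measure of $\T\setminus I$. Hence $\bar A-B$ vanishes on $\mathrm{int}\,I$ and extends harmonically across it. It follows that $A$ and $B$ extend analytically.

On $\mathrm{int}\,I$ we have $AB=|A|^2\le1$. If $AB=1$ at some point there, the derivative of $AB$ vanishes at this point, which contradicts $|AB|\le|z|$. So $AB\ne1$ on $\mathrm{int}\,I$.

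Fix $w\in\D$ and write $A_w=A(w)$, $B_w=B(w)$. Blaschke products satisfy $A_j(z)=1/\overline{A_j(1/\bar z)}$. Therefore the inner and outer boundary values of the limit of (\ref{AB}) at $x\in\mathrm{int}\,I$ have the sum
\[
\frac{(A-A_w)(B-B_w)-(1-BA_w)(1-AB_w)}{(x-w)^2(1-AB)(1-A_wB_w)}=-\frac1{(x-w)^2}.
\]
Let $f=\tilde\psi$ with $\psi\in C_0^\infty(\mathrm{int}\,I)$, and extend $f$ harmonically to $\D$. Expanding $G$ in power series, we find for $\varrho<1$
\[
\cN[f(\varrho\,\cdot)]=i\int_\T\psi(x)\Big(\varrho x\,G(\varrho x)+\frac x\varrho\,G(x/\varrho)\Big)\frac{|dx|}{2\pi}+\mathrm{const}.
\]
Take the covariance with $G(w)=\sum_{m\ge1}\bar p_mw^{m-1}$, and let $j\to\infty$ and then $\varrho\to1$. We obtain
\[
\lim_j\Cov_j(\cN[f],G(w))=-i\int_\T\frac{\psi(x)x}{(x-w)^2}\frac{|dx|}{2\pi}=\sum_{m\ge1}m\hat f_mw^{m-1}.
\]
Together with (\ref{apr}) this proves the lemma. $\square$

\medskip
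For $0<a<1$ and $1/2\le r<1$ introduce the Gaussian field
\begin{equation}\label{Xi}
\Xi(x)=\sum_{m\ge1}\Big(\frac{ar^m}m\Big)^{1/2}(\tau_mx^m+\bar\tau_m\bar x^m),\qquad \E\,\Xi(x)\Xi(y)=-2a\log|1-rx\bar y| .
\end{equation}
Here $\tau_m$ are independent standard complex Gaussian variables.

\begin{proposition}\label{p:1}
For every $\nu$ we have $0\le(1-|z|^2)^2\partial\bar\partial S\le2$. If $\nu=e^{\Xi}\nu_0$ with a nonrandom $\nu_0$, then for $|z|\le r$
\begin{equation}\label{key}
\E\,\delta(z)\le\frac{40}a(1-|z|^2)^2\,\E\,\partial\bar\partial S(z).
\end{equation}
\end{proposition}

\textit{Proof.} Let $\Phi_k$ be the monic orthogonal polynomials of $\nu$, $\Phi_k^*$ the reversed ones, and $c_k=\Phi_k(0)$. We have $|c_k|\le1$, with equality if $k=0$ or $k$ is the number of atoms. The Szeg\H{o} recursions \cite{Si} read
\[
x\Phi_k=\Phi_{k+1}-c_{k+1}\Phi_k^*,\qquad \Phi_k=(1-|c_k|^2)x\Phi_{k-1}+c_k\Phi_k^* .
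\]
By (\ref{cov}), in the $k$-point ensemble
\begin{equation}\label{ck}
\Var p_1=D_{k+1}D_{k-1}/D_k^2=1-|c_k|^2 .
\end{equation}
If $\nu$ is multiplied by $1+\varepsilon f$, the derivative of $\Phi_k$ at $\varepsilon=0$ is $-P_k(f\Phi_k)$. Also $P_k\Phi_k^*=\Phi_k^*-\bar c_k\Phi_k$ and $P_k(\bar x\Phi_k^*)=0$. Hence for the measures $e^{tx+\bar t\bar x}\nu$
\begin{equation}\label{flow}
\partial_tc_k=(1-|c_k|^2)c_{k+1},\qquad\partial_{\bar t}c_k=-(1-|c_k|^2)c_{k-1}.
\end{equation}

Let $b_z(x)=(x-z)/(1-\bar zx)$, so that $|b_z'(x)|=(1-|z|^2)|x-z|^{-2}$ on $\T$. Let $\nu^z$ be the image of $|b_z'|^{1-n}\nu$ under $b_z$. The $k$-point ensemble of $\nu^z$ is the image of the $k$-point ensemble of $|b_z'|^{k-n}\nu$, and the two have the same $D_k$. Since $\overline{b_z(x)}=-\bar z+(1-|z|^2)/(x-z)$, formula (\ref{ck}) gives $\delta(z)=|c_n(\nu^z)|^2$ and
\[
T(z)=(1-|z|^2)^2\,\frac{D_{n+1}(|x-z|^{-2}\nu)\,D_{n-1}(|x-z|^2\nu)}{D_n(\nu)^2}.
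\]
Now $\partial\bar\partial\log D_{n\pm1}(|x-z|^{\mp2}\nu)$ is the variance of $G(z)$ in the corresponding ensemble. By (\ref{ck}) again, it equals $(1-|c_{n\pm1}(\nu^z)|^2)(1-|z|^2)^{-2}$. Therefore
\begin{equation}\label{lap}
(1-|z|^2)^2\partial\bar\partial S(z)=|c_{n+1}(\nu^z)|^2+|c_{n-1}(\nu^z)|^2=:F .
\end{equation}
This proves the first assertion.

Write $b_z+z=\sum_m(ar^m/m)^{1/2}e_mx^m$. For $|z|\le r$
\[
s^{-1}:=\sum|e_m|^2=\frac{(1-|z|^2)^2}{ar(1-|z|^2/r)^2}\in[1/a,8/a].
\]
Project $(\tau_m)$ on $(e_m)$. Up to a constant function, $\Xi=tb_z+\bar t\,\bar b_z+\Xi'$, where $t$ is complex Gaussian, $\E|t|^2=s$, and $\Xi'$ is independent of $t$. Condition on $\Xi'$. Then $c_k=c_k(\nu^z)$ depend on $t$ according to (\ref{flow}). We may assume $|c_{n+1}|<1$, since otherwise $F\ge1$. The Gaussian Poincar\'e inequality and integration by parts give
\[
\Var c_n\le s\,\E F,\qquad \E\{tc_{n+1}\}=-s\,\E\{(1-|c_{n+1}|^2)c_n\}.
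\]
The second relation implies $|\E c_n|\le(1+s^{-1/2})(\E F)^{1/2}$. Hence $\E|c_n|^2\le5s^{-1}\E F$, which is (\ref{key}). $\square$

\medskip
We finish the section by explaining how such fields arise. Let $\cX$ be a random $n$-point subset of a finite set $U$, with probabilities $\pi(\cX)$. Let $Z$ be a centered Gaussian field with covariance $K$. Given $\cX$, sample $Z$ from its law reweighted by $\exp\sum_{x\in\cX}Z(x)$, which only shifts its mean. We say that $Z$ is \textit{tilted by} $\cX$. By the Bayes formula,
\begin{equation}\label{post}
\Pb\{\cX|Z\}\propto\pi(\cX)\exp\Big\{\sum_{x\in\cX}Z(x)-\frac12\sum_{x,y\in\cX}K(x,y)\Big\}.
\end{equation}
Suppose that $\cX'$ is obtained from $\cX$ by moving one point $x$ to $x'$, by a rule which does not involve $Z$. Then
\begin{equation}\label{llr}
\log\frac{\Pb\{\cX'|Z\}}{\Pb\{\cX|Z\}}=\log\frac{\pi(\cX')}{\pi(\cX)}+\varsigma\mathcal Z-\frac{\varsigma^2}2,\qquad \varsigma^2=K(x,x)+K(x',x')-2K(x,x'),
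\end{equation}
where $\mathcal Z$ is standard normal given $\cX$. We will combine (\ref{post}) with the identity
\begin{equation}\label{reg}
-\log|x-y|=-\log|1-rx\bar y|+E(x,y)+\frac{\log r}2,\quad E(x,y)=\frac12\log\Big(1+\frac{(1-r)^2}{r|x-y|^2}\Big).
\end{equation}

\section{Proof of Theorems \ref{t:1} and \ref{t:2}(i)}\label{s:3}

In this section $b=\beta/2<1$ and $a=1-b$. By the ensemble with an integrable weight $w\ge0$ we mean $n$ points on $\T$ with the density proportional to $\Delta(\cX)^\beta\prod w(x_i)$. For $z,z'\in\D$ put
\[
\Lambda_n(f)=\log\E\,e^{\cN^\circ[f]},\qquad f_z(x)=\log|x-z|,\qquad [z,z']=\tfrac12\big(|1-z\bar z'|^2+|z-z'|^2\big).
\]
We call a symmetric kernel \textit{hyperbolic} if each of its finite principal submatrices has at most one positive eigenvalue. This property is preserved by pointwise limits and by multiplication by $u(z)u(z')$ with $u>0$.

\begin{lemma}\label{l:3}
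For every weight and every real bounded $g$, the kernel $[z,z']^b\exp\Lambda_n(g+\beta f_z+\beta f_{z'})$ is hyperbolic on $\D$. Moreover, $\Var\cN[f]\le C|f|_*^2$ and $0\le\Lambda_n(f)\le C|f|_*^2$, where $C$ depends only on $\beta$.
\end{lemma}

\textit{Proof.} We use the following result \cite[Theorems 2.16 and 2.25]{BH}. Let a homogeneous polynomial of degree $d$ have positive coefficients. Suppose that all its partial derivatives of order $d-2$ are quadratic forms with at most one positive eigenvalue. Then its Hessian at any point with nonnegative coordinates has at most one positive eigenvalue.

With $k=2z/(1+|z|^2)$ we have $2[z,z']=(1+|z|^2)(1+|z'|^2)(1-\Re k\bar k')$. Since $(1-t)^b=1-\sum_{j\ge1}\gamma_jt^j$ with $\gamma_j\ge0$, the kernel $[z,z']^b$ is hyperbolic. For finitely many points $z_i\in\D$ consider the polynomial
\[
\sum_{i_1,\dots,i_{n+2}}y_{i_1}\cdots y_{i_{n+2}}\prod_{k<l}[z_{i_k},z_{i_l}]^b .
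\]
Its derivatives of order $n$ have Hessians of the form $u_i[z_i,z_j]^bu_j$, so the result applies. Evaluate the Hessian at measures $\sum y_i\delta_{z_i}$ which converge weakly to $e^gw|dx|$. Since $[x,z]=|x-z|^2$ for $x\in\T$, the first assertion follows.

Take $g=-\beta f_z-\beta f_{z'}$. The $2\times2$ minor at $z,z'$ is nonpositive, so
\[
\Lambda_n(\beta f_z-\beta f_{z'})+\Lambda_n(\beta f_{z'}-\beta f_z)\le b\log\frac{[z,z']^2}{[z,z][z',z']}=\beta\log\cosh d(z,z'),
\]
where $d$ is the hyperbolic distance. Letting $z'\to z$ gives $\Var G(z)\le4\beta^{-1}(1-|z|^2)^{-2}$. Hence $\Var p_m\le Cm^2$ and $\Var\cN[f]\le C|f|_*^2$. This holds for all weights, so it bounds the second derivative of $\Lambda_n$ at every point. $\square$

\medskip
Both theorems will be derived from a local statement. It requires nothing of the weight outside $O$.

\begin{proposition}\label{p:2}
Consider the ensembles with weights $w_n$, and a nonempty open set $O\subset\T$. Assume that for some $L=L_n=n^{o(1)}$
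\begin{align}
&0<w_n(x)\le Lw_n(y)\quad\hbox{for }x,y\in O,\ |x-y|\le1/n,\label{A1}\\
&\int_O\Pb\{\dist(x,\cX)>L/n\}|dx|\to0 .\label{A2}
\end{align}
Then $\Lambda_n(f)\to\|f\|^2/\beta$ for every $f\in W(O)$.
\end{proposition}

\textit{Proof. Step 1: reduction to unitary ensembles.} Increasing $L$, we assume that $L\ge\log n$ and that (\ref{A2}) holds with $L/3$. Let $U$ be the union of $\cX$ and an independent Poisson process of intensity $nL^4|dx|$. Given $U$, the set $\cX\subset U$ has probabilities proportional to $\Delta(\cX)^\beta\prod w_n(x)$.

Put $r=1-L^{-10}/n$ and take $\Xi$ from (\ref{Xi}). Let $\zeta$ be an independent Gaussian vector on $U$ with covariances $2aE(x,y)$ for $x\ne y$ and variances $d_x=2a\sum_{y\in U\setminus\{x\}}E(x,y)$. This matrix is diagonally dominant, hence nonnegative. Tilt $\Xi$ and $\zeta$ by $\cX$, and put $\omega=(U,\Xi,\zeta)$. Since $\beta+2a=2$, formulas (\ref{post}) and (\ref{reg}) show that, given $\omega$, $\cX$ is the $\nu$-ensemble with
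\[
\nu=\sum_{x\in U}w_n(x)e^{\Xi(x)+\zeta_x-d_x/2}\delta_x .
\]
The measure $\nu$ has more than $n$ atoms outside an event of probability $o(1)$ which depends only on $U$. We discard this event in Step 2. The following bound is proved in Section \ref{s:5}.

\begin{lemma}\label{l:4}
For each closed arc $I\subset O$ there is $C$ such that
\[
\int_I\Pb\{S(e^{-1/n}x)>C\log L\}|dx|\to0 .
\]
\end{lemma}

\textit{Step 2: conditional covariances.} Write $z=e^{-y+i\theta}$ and $s(y)=\int_IS\,d\theta$. By Lemma \ref{l:1}, $|\nabla S|\le C/y$ for $y\le1$, and the oscillation of $S$ on the circle $y=1/n$ is at most $C\log n$. So Lemma \ref{l:4} gives $s(1/n)=o(\log n)$ in probability. Integrating by parts and using $|\int_IS_{\theta\theta}d\theta|\le C/y$, we get
\[
\mathcal M:=\int_{1/n}^1\Big(y-\frac1n\Big)\int_I(S_{yy}+S_{\theta\theta})\,d\theta\,dy\le s(1/n)+C .
\]
Also $0\le\mathcal M\le C\log n$ by Proposition \ref{p:1}. Hence $\E\mathcal M=o(\log n)$. Given $(\cX,U,\zeta)$, the field $\Xi$ is (\ref{Xi}) plus a fixed function. Thus (\ref{key}) applies and yields
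\[
\int_{2/n}^{n^{-1/2}}\frac{dy}y\int_I\E\,\delta(e^{-y+i\theta})d\theta=o(\log n).
\]
So the inner integral tends to zero along some sequence $y_n\to0$. Apply Lemma \ref{l:2} along almost surely convergent subsequences, and use a partition of unity. For $f\in W(O)$ and real smooth $g$ we get
\begin{equation}\label{qcov}
\Cov(\cN[f],\cN[g]\,|\,\omega)\to\langle f,g\rangle\quad\hbox{in probability.}
\end{equation}

From now on test functions have zero mean. When we shift $\Xi$ by a smooth function $k$, we replace $k$ by its Fourier sum of order $\sqrt n$. The error is $O(n^{-10})$ in $C^2$ and is negligible below. The squared Cameron--Martin norm of this sum tends to $\|k\|^2/a$. Since it is bounded, the shift takes events of probability $o(1)$ to events of probability $o(1)$. Therefore (\ref{qcov}) remains true for the $e^k\nu$-ensemble, for each fixed real smooth $k$.

\textit{Step 3: the Gaussian factor.} Let $\ell_\omega(k)=\log\E\{e^{\cN[k]}|\omega\}$ and $m_\omega(k)=\E\{\cN[k]|\omega\}$. Integrating the covariances along the segments from $0$ to $g$ and from $g$ to $g+f/b$, we obtain for $f\in W(O)$
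\begin{equation}\label{ell}
\ell_\omega(g+f/b)=\ell_\omega(g)+\frac{m_\omega(f)+\langle f,g\rangle}b+\frac{\|f\|^2}{2b^2}+\varepsilon_n .
\end{equation}
Here $\varepsilon_n\to0$ in probability, and $|\varepsilon_n|\le C(f,g)$ by (\ref{apr}).

The law of $\omega$ has the density $\mathrm{const}\cdot D_n(\nu)$ with respect to a measure under which $\Xi$ is the centered field (\ref{Xi}), independent of $(U,\zeta)$. So the Cameron--Martin formula gives, for a shift $k$,
\[
\E\,e^{\cN[g+f]}=\E\exp\Big\{\ell_\omega(g+f+k)-(k,\Xi)_{CM}-\tfrac12(k,k)_{CM}\Big\}.
\]
Take $k=af/b$, so that $f+k=f/b$, and insert (\ref{ell}). We obtain
\begin{equation}\label{fac}
e^{\Lambda_n(g+f)}=\exp\Big\{\frac{\|g+f\|^2-\|g\|^2}{2b}+o(1)\Big\}\,\E\,e^{\cN^\circ[g]+\xi_n(f)+\varepsilon_n},
\end{equation}
where $\xi_n(f)=m_\omega(f)/b-(af/b,\Xi)_{CM}-\E\cN[f]$ is linear in $f$. The same formula for $(2g,2f)$ and Lemma \ref{l:3} show that $e^{\cN^\circ[g]+\xi_n(f)}$ is bounded in $L_2$. Hence $\varepsilon_n$ may be dropped from (\ref{fac}).

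By Lemma \ref{l:3}, every subsequence has a further subsequence along which $\Lambda_n$ converges on $C^\infty(\T)$ to some $\Lambda$. Let $\Pi$ be the orthogonal projection on the closure of $W(O)$ with respect to $\langle\cdot,\cdot\rangle$. On a finite-dimensional space of test functions $k$, approximate $\Pi$ by linear maps $\Pi'$ with values in $W(O)$. Apply (\ref{fac}) with $f=\Pi'k$ and $g=k-\Pi'k$. It shows that $\exp\{\Lambda(k)-\|\Pi k\|^2/\beta\}$ is an everywhere finite limit of Laplace transforms of probability measures. So it is such a transform itself. By the Kolmogorov theorem, there is a process $\xi$, linear in $k$, with
\begin{equation}\label{xi}
\Lambda(k)=\|\Pi k\|^2/\beta+\log\E\,e^{\xi(k)},\qquad\E\,\xi(k)=0,\qquad\E\,\xi(k)^2\le C|k|_*^2 .
\end{equation}
It remains to prove that $\xi=0$ on $W(O)$.

\textit{Step 4: the remainder vanishes.} Fix a proper closed arc $I\subset O$ and the sector $\Omega=\{\varrho x:0\le\varrho<1,\ x\in I\}$. Put $e_z=(1-\Pi)f_z$. We claim that
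\begin{equation}\label{ez}
\|e_z-e_{z'}\|\le C(2-|z|-|z'|),\qquad z,z'\in\Omega .
\end{equation}
Indeed, the angular derivative of $\tilde f_z-\tilde f_{z'}$ is half the difference of two Poisson kernels. Hence outside a slightly larger arc $I_1\subset O$ this function is a constant plus $O(2-|z|-|z'|)$ in $C^1$. Subtract the constant and multiply by a function from $C_0^\infty(O)$ which equals $1$ near $I_1$. This approximates $f_z-f_{z'}$ by an element of $W(O)$ with the accuracy (\ref{ez}).

Write $\xi(z)=\xi(f_z)$. This is a harmonic function of $z$ with values in $L_2(\Pb)$. We have $\langle f_z,f_{z'}\rangle=-\frac12\log|1-z\bar z'|$. Insert (\ref{xi}) in Lemma \ref{l:3} and remove the factors which depend on one variable only. We find that
\begin{equation}\label{hyp}
\kappa(z,z')\,\E\,e^{\xi(g)+\beta\xi(z)+\beta\xi(z')},\qquad
\kappa(z,z')=2^{-b}\Big(1+\Big|\frac{z-z'}{1-z\bar z'}\Big|^2\Big)^be^{\beta\|e_z-e_{z'}\|^2},
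\end{equation}
is a hyperbolic kernel. By (\ref{ez}), $2^{-b}\le\kappa\le C$ on $\Omega$. Also $\kappa(\varrho x,\varrho x')\to1$ as $\varrho\to1$, for distinct $x,x'\in I$.

Let $z\in\Omega$ and $M(t)=\E\,e^{t\xi(z)}\ge1$. Take $g=(t-\beta)f_z$ and the minor of (\ref{hyp}) at $z,0$. Since $f_0=0$, we get $M(t+\beta)M(t-\beta)\le CM(t)^2$. By induction, $M(j\beta)\le C_j$ for all $j\in\Z$, uniformly in $\Omega$. In particular, $\xi(z)$ is bounded in $L_2(\Pb)$ on $\Omega$. By the Fatou theorem for Hilbert space valued functions, it has radial limits $\xi(x)$ for almost all $x\in I$. By the moment bounds, $e^{\beta\xi(\varrho x)}\to e^{\beta\xi(x)}$ in $L_2(\Pb)$.

Now take $g=0$ in (\ref{hyp}), integrate over $\varrho I\times\varrho I$ against bounded real functions $u_i(x)u_j(x')$, and let $\varrho\to1$. The limit is the Gram matrix of the vectors $\int_Iu_i(x)e^{\beta\xi(x)}|dx|$ in $L_2(\Pb)$. It has at most one positive eigenvalue, so its rank is at most one. Therefore the variables $e^{\beta\xi(x)}$ are proportional to each other for almost all $x\in I$. Since $\E\xi(x)=0$, the variable $\xi(x)$ does not depend on $x$.

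Every $f\in W(\mathrm{int}\,I)$ equals, up to a constant, $\int_Iu(x)f_x|dx|$. Here $u$ is proportional to the angular derivative of $\tilde f$, so $\int_Iu\,|dx|=0$. Hence $\xi(f)=\lim_{\varrho\to1}\int_Iu(x)\xi(\varrho x)|dx|=0$. A partition of unity extends this to $W(O)$. $\square$

\medskip
\textit{Proof of Theorem \ref{t:1}.} The Cayley transform turns (\ref{model}) into an ensemble on $\T$. Let $O$ be the image of $\mathrm{int}\,\sigma$. Condition (\ref{A1}) follows from C1--C2.

To check (\ref{A2}) we use the standard energy estimate (cf.\ \cite{BPS}). Let $\mu_n=n^{-1}\sum\delta_{\lambda_i}$ and
\[
\mathcal D=-\iint\log|\lambda-\mu+i/n|\,d(\mu_n-\rho)^{\otimes2}=\int_0^\infty e^{-k/n}|\hat\mu_n(k)-\hat\rho(k)|^2\frac{dk}k .
\]
Put $\mathcal E=\iint\log|\lambda-\mu|\rho(\lambda)\rho(\mu)d\lambda d\mu-\int V\rho$. Since $\rho$ is bounded, replacing $\lambda_i-\lambda_j$ by $\lambda_i-\lambda_j+i/n$ gives
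\[
\sum_{i\ne j}\log|\lambda_i-\lambda_j|-n\sum_iV(\lambda_i)\le n^2(\mathcal E-\mathcal D)+n\sum_i(v(\lambda_i)-v^*)+Cn\log n .
\]
The Jensen inequality with $\rho^{\otimes n}$ and C2 give $\log Q_{n,\beta}\ge bn^2\mathcal E-Cn\log n$. Hence
\begin{equation}\label{en}
\Pb\{\mathcal D>Cn^{-1}\log n\}\le e^{-n}.
\end{equation}
Let $\mathcal P_y$ be the Poisson kernel on $\R$. Then $\int|\mathcal P_y*(\mu_n-\rho)|^2\le C\mathcal D/y$ for $y\ge1/n$. So for $y=n^{-1}\log^2n$ and $y'=n^{-1}\log^3n$, both $\mathcal P_y*\mu_n$ and $\mathcal P_{y'}*\mu_n$ tend to $\rho$ in $L_2(\R)$, in probability. If there is no eigenvalue within $y'$ of $\lambda$, the first function at $\lambda$ is at most $2y/y'$ times the second. Since $\rho>0$ almost everywhere on $\sigma$, (\ref{A2}) follows.

Next, with probability tending to one, all eigenvalues lie in any fixed neighborhood $\sigma'$ of $\sigma$. Indeed, outside the event in (\ref{en}) $\mu_n$ is weakly close to $\rho$. Bound the unnormalized conditional density of one eigenvalue, given the others, by upper semicontinuity of the logarithmic kernel. Bound its normalization from below by the Jensen inequality with $\rho$. The conditional probability to leave $\sigma'$ is then at most $e^{o(n)}\int_{\R\setminus\sigma'}e^{nb(v-v^*)}d\lambda\le e^{-cn}$.

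Consider now
\[
F(z)=\frac{X^{1/2}(z)}{\pi i}\int_\sigma\frac{\varphi(\mu)d\mu}{(\mu-z)X_+^{1/2}(\mu)}.
\]
By (\ref{per}), $F$ is analytic at infinity. By (\ref{psi}), $F(\lambda+i0)=\varphi(\lambda)+X_+^{1/2}(\lambda)R(\lambda)$, and $R$ is real and smooth. Taking the real and imaginary parts, we obtain
\[
\varphi=-\tilde\psi_\varphi-\chi+\mathrm{const},\qquad\chi=R\,\Re X_+^{1/2}.
\]
Here $\psi_\varphi$ is supported in $\sigma$, and $\chi$ vanishes on $\sigma$.

Both functions have square root singularities at the points $E_\alpha$. Cut them near these points into smooth dyadic pieces. The $j$th piece is supported on an interval of length $O(2^{-j})$, and its $l$th derivative is $O(2^{jl-j/2})$. Lemma \ref{l:3} holds for all weights, so it may be applied after an affine change of $\lambda$ which makes this interval of unit length. Thus the linear statistics of the piece and of its conjugate function have standard deviations $O(2^{-j/2})$, for any weight. The norm $\|\cdot\|$ of the piece is also $O(2^{-j/2})$.

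Remove the pieces with $j>J$. The remaining part of $\psi_\varphi$ belongs to $C_0^\infty(\mathrm{int}\,\sigma)$, so Proposition \ref{p:2} applies to its conjugate function. The remaining part of $\chi$ vanishes near $\sigma$. Its linear statistic is zero with probability tending to one and has a bounded variance, so its fluctuation tends to zero in probability. Letting $n\to\infty$ and then $J\to\infty$, we see that $\cN^\circ[\varphi]$ is asymptotically normal with the variance $2\|\psi_\varphi\|^2/\beta$. Lemma \ref{l:3} gives the convergence of exponential moments. $\square$

\medskip
\textit{Proof of Theorem \ref{t:2}(i).} Apply Proposition \ref{p:2} with $O=\T$. Condition (\ref{A1}) follows from C2. Condition (\ref{A2}) follows from the same energy estimate, with the uniform $\rho$ and the kernel $\log|1-(1-n^{-1})x\bar y|$. $\square$

\section{Proof of Theorem \ref{t:3}}\label{s:4}

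Put $x_j=e^{2\pi ij/N}$, $k_m=2\pi m/N$ and $\hat q(m)=\sum_jq_jx_j^m$. Inverse matrices are taken on the vectors with zero sum. As in \cite{Sc,KH}, we associate with (\ref{chain}) two neutral Coulomb gases. The weight of each contains a factor $e^{-(q,\cG q)/2}$ with a circulant matrix $\cG$.

The first gas consists of the increments $q_j=u_{j+1}-u_j$. Here $\hat\cG(k)=\hat\cA(k)/(4\sin^2(k/2))$. The remaining factor of its law is invariant under the addition of integer vectors with zero sum.

The second gas consists of $q\in\Z^N$ with $\sum q_j=0$. Here $\cG=4\pi^2\cA^{-1}$, and the remaining factor is $\prod_jI_{q_j}$. The numbers $I_l>0$ are the Fourier coefficients of $e^{g\cos2\pi u}$, and $I_l=1$ if $g=\infty$. The recursion for the Bessel functions gives $|\log(I_{l+1}/I_l)|\le C(1+|l|)$.

Expand the periodic factor of (\ref{chain}) in the Fourier series and compute the Gaussian integral. For $\sum f_j=0$ we get
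\begin{equation}\label{dual}
\E\,e^{(f,u)}=e^{(f,\cA^{-1}f)/2}\;\E^{(2)}\cos\big(2\pi(f,\cA^{-1}q)\big),
\end{equation}
where $\E^{(2)}$ refers to the second gas. For either gas put $s_m=N^{-1}\hat\cG(k_m)\E|\hat q(m)|^2$, $1\le m\le N/2$. The second order terms of (\ref{dual}) give
\begin{equation}\label{sum}
s_m^{(1)}=N^{-1}\hat\cA(k_m)\E|\hat u(m)|^2=1-s_m^{(2)}.
\end{equation}
In particular, $0\le s_m\le1$. By (\ref{symb}), $\hat\cG(k)\ge c/|k|$ and $\hat\cG(k)=\pi\beta'/|k|+O(1)$. Here $\beta'=\beta$ for the first gas and $\beta'=4/\beta$ for the second.

\begin{proposition}\label{p:3}
If one of the two gases has $\beta'<2$, then for this gas
\[
\sum_{m=1}^{N/2}\frac{1-s_m}m\le C ,
\]
and $s_m\to1$ as $N\to\infty$ for each fixed $m$.
\end{proposition}

\textit{Proof.} Let $\cX$ be uniformly distributed over the subsets of $U=\{x_j\}$ of odd cardinality, independently of $q$. Put $q^0=q-\mathbf 1_\cX$. Given $q^0$, the set $\cX$ has $n=-\sum q_j^0$ points, and $1\le n<N$. Its weight is $\exp\{-(\mathbf 1_\cX,\cG\mathbf 1_\cX)/2\}$ times a product of positive one-point factors.

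Take $a=1-\beta'/2$ and $r=1-1/N$. The circulant matrix $\mathcal L_{ij}=-\log|1-rx_i\bar x_j|$ has the eigenvalues
\[
\frac N2\sum_{l\equiv m\ (\mathrm{mod}\ N)}\frac{r^{|l|}}{|l|}=\frac{\pi}{|k_m|}+O(1),\qquad 0<|m|\le N/2 .
\]
So $\cG-\beta'\mathcal L$ is the sum of a matrix with equal entries and a matrix of bounded norm. The off-diagonal matrix $E(x_i,x_j)$ of (\ref{reg}) has bounded row sums. Hence there is a symmetric matrix $K$ of bounded norm such that
\[
\cG_{ij}+2a\mathcal L_{ij}+K_{ij}=-2\log|x_i-x_j|+\mathrm{const},\qquad i\ne j .
\]
Adding a bounded multiple of the identity, we make $K$ nonnegative.

Take $\Xi$ from (\ref{Xi}) and an independent Gaussian vector $\zeta$ with covariance $K$. Tilt them by $\cX$ and put $\omega=(q^0,\Xi,\zeta)$. By (\ref{post}), given $\omega$, $\cX$ is a $\nu$-ensemble with $\nu=e^\Xi\nu_0$, where $\nu_0$ depends only on $(q^0,\zeta)$.

We first show that
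\begin{equation}\label{Smic}
\E\,S(z)\le C,\qquad|z|=r .
\end{equation}
Divide $U$ into pairs of adjacent sites, and number the pairs cyclically, starting from the one nearest to $z$. Let $J$ be the number of the first pair which contains exactly one point of $\cX$. It exists because $n$ is odd. It is independent of $q$ and has a geometric tail. Let $\cX'$ be obtained by moving this point to the other site of the pair. The map $\cX\mapsto\cX'$ is an involution. Given $\omega$ and $\{\cX,\cX'\}$, the variance of $G(z)$ is at least $cN^2J^{-4}e^{-|\ell|}$, where $\ell$ is the left side of (\ref{llr}). By the Jensen inequality,
\[
\E\,S(z)\le C+4\,\E\log J+\E|\ell| .
\]
Let $e=\mathbf 1_{\cX'}-\mathbf 1_\cX$. Since $s_m\le1$, we have $\E(e,\cG q)^2\le(e,\cG e)\le C$ and $\E q_j^2\le C$. Also $\varsigma^2\le C$ in (\ref{llr}). Hence $\E|\ell|\le C$, and (\ref{Smic}) follows.

Green's formula, the bound $S\ge0$, and (\ref{key}) applied conditionally on $(q,\cX,\zeta)$ now give
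\begin{equation}\label{green}
\int_{|z|<r}\log\frac r{|z|}\;\frac{\E\,\delta(z)}{(1-|z|^2)^2}\,d^2z\le C .
\end{equation}
Put $\delta_m=1-m^{-1}\E\Var(p_m|\omega)$. By (\ref{apr}), $\delta_m\ge0$. The mean of $(1-|z|^2)^{-2}\E\delta(z)$ over $|z|=\varrho$ is $\sum m\delta_m\varrho^{2m-2}$. So (\ref{green}) says that $\sum r^{2m}\delta_m/m\le C$, and thus
\begin{equation}\label{dm}
\sum_{m\le N/2}\delta_m/m\le C .
\end{equation}
It also follows from (\ref{green}) that the mean of $\E\delta$ over some circles $|z|=\varrho_N\to1$ tends to zero. Lemma \ref{l:2} with $I=\T$ gives $\delta_m\to0$ for fixed $m$.

Finally we remove the conditioning. Let $\gamma^2=ar^m/m$. After the tilt, $\bar\tau_m=\gamma p_m+\tau'$, where $\tau'$ is a standard complex Gaussian variable independent of $(q,\cX)$. Thus $\gamma\hat q(m)+\tau'$ is a function of $\omega$. Put $y_m=\E|\hat q(m)|^2/m\le C$. The mean conditional variance of $\hat q(m)$ is at most the mean square error of its best linear estimate from $\gamma\hat q(m)+\tau'$. Therefore
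\[
1-\delta_m\le\frac{y_m}{1+ar^my_m},\qquad\hbox{so that}\qquad 1-(1-ar^m)y_m\le C\delta_m .
\]
Both $(1-ar^m)y_m$ and $s_m$ equal $\beta'y_m/2+O(m/N)$. Hence $1-s_m\le C(\delta_m+m/N)$, and the proposition follows from (\ref{dm}). $\square$

\medskip
\textit{Proof of Theorem \ref{t:3}.} By (\ref{sum}),
\[
\E(u_j-u_0)^2=\frac1N\sum_{m\ne0}\frac{2(1-\cos jk_m)}{\hat\cA(k_m)}\,s^{(1)}_{|m|},
\]
and the coefficient of $s_{|m|}^{(1)}$ here is at most $C/|m|$.

If $\beta>2$, the second gas has $\beta'<2$. Since $s_m^{(1)}=1-s_m^{(2)}$, the sum is bounded by Proposition \ref{p:3}.

If $\beta<2$, we apply the proposition to the first gas. Replacing $s^{(1)}_m$ by $1$ changes the sum by $O(1)$, and the resulting sum is $2(\pi^2\beta)^{-1}\log j+O(1)$ by (\ref{symb}). Lastly, take $f_j=tN^{-1}f(x_j)$ in (\ref{dual}). The second moment of the argument of the cosine is at most $C\sum_{m\le\deg f}s_m^{(2)}$, which tends to zero. This gives the Gaussian limit. $\square$

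\section{Bounds for local moves and for defects}\label{s:5}

\textit{Proof of Lemma \ref{l:4}.} Fix $x_0\in I$. We use the angle as the coordinate near $x_0$, and denote by $x$ the first particle to the left of $x_0$. Call an event \textit{likely} if the probability of its complement, integrated over $x_0\in I$, tends to zero. The following events are likely.

(a) For all $s>0$ there are at most $nLs$ particles within $s$ of $x_0$. By the Hardy--Littlewood inequality, for every $\cX$ this fails only on a set of $x_0$ of measure $O(1/L)$.

(b) The particle $x$ is within $L/n$ of $x_0$. This follows from (\ref{A2}) with $L/3$, after a rotation by $L/2n$.

(c) There is no other particle within $L^{-5}/n$ of $x$. To see this, condition on the other particles. Then $x$ lies between its left neighbor $x_-$ and $x_0$, with a density proportional to $w_ne^{\beta H}$, where $H(x)=\sum_{y\in\cX\setminus\{x\}}\log|x-y|$. Negative terms in $H'$ come only from the particles to the right of $x_0$. So (a) gives $H'\ge-CnL\log n\ge-CnL^2$. With (\ref{A1}) this shows that near $x_0$
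\begin{equation}\label{move}
\hbox{a move to the right by at most }2L^{-3}/n\hbox{ divides the density by at most }CL .
\end{equation}
By (a), no particle is closer than $1/nL$ to $x_0$. By (b), we may assume that $x_-$ is within $2L/n$ of $x_0$. Then (\ref{move}) shows that $x$ is within $L^{-5}/n$ of $x_-$ with conditional probability $O(1/L)$.

(d) Let $x'$ be the first Poisson point at least $L^{-3}/n$ to the right of $x$. Then $x'$ is within $2L^{-3}/n$ of $x$, the arc of length $L/n$ to the left of $x_0$ contains at most $3L^5$ points of $U$, and $d_x+d_{x'}\le1$. For the last bound use $E(x,y)\le CL^{-20}(n|x-y|)^{-2}$. By (a)--(c) the particles contribute $O(L^{-8})$, and the Poisson points contribute $O(L^{-12})$ in probability.

Let $p(\cdot)$ be the conditional law of $x$ given $\omega$ and the other particles. By (b) and the count in (d), it is likely that $p(x)\ge L^{-6}$. In (\ref{llr}) we have $\varsigma^2\le C\log L$ by (d). So by (\ref{move}) it is also likely that $p(x')\ge L^{-C}$. For $z=e^{-1/n}x_0$ the variance of $G(z)$ under $p$ is then at least
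\[
p(x)p(x')\Big|\frac1{x-z}-\frac1{x'-z}\Big|^2\ge n^2L^{-C}.
\]
By the Markov inequality, it is likely that this bound has conditional probability at least $1/2$ given $\omega$. In that case $T(z)\ge L^{-C}$. $\square$

\medskip
\textit{Proof of Theorem \ref{t:2}(ii).} Identify $\T$ with $\R/n\Z$ and put $d(t)=(n/\pi)|\sin(\pi t/n)|$. Fix $\kappa\in(0,1)$ and set
\[
\varepsilon=n^{-\kappa},\qquad M=n^{\kappa/10},\qquad K=\lceil20/\kappa\rceil .
\]
The intervals $[j-\varepsilon,j+\varepsilon]$, $j\in\Z/n\Z$, are called wells. Let the weight be $1$ in the wells and $\varepsilon^2$ outside them. We will prove that for large $n$, with probability at least $1-n^{-\kappa/3}$,
\begin{equation}\label{frozen}
\Big|\cN[f]-\sum_jf(e^{2\pi ij/n})\Big|\le n^{-\kappa/20}\sup|f'|\quad\hbox{for all }f\in C^1(\T).
\end{equation}
By the rotation symmetry, for smooth $f$ the sum over $j$ is $\E\cN[f]+o(1)$. So the assertion follows on letting $\kappa=\kappa_n\to0$ sufficiently slowly.

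\textit{Defects.} Call the leftmost particle in each occupied well regular. All other particles are defects of charge $+1$. The centers of the empty wells are defects of charge $-1$. The total charge is zero.

A nonempty neutral set of at most $K$ defects is \textit{removable} if it lies in an arc of length $l\in[1,n/M]$ and all other remaining defects are at distance at least $Ml$ from this arc. Remove such sets one after another, by a fixed rule, as long as possible. Call the set $\Gamma$ of the remaining defects the core.

The removed sets with $l\in[2^i,2^{i+1})$ are at distance at least $M2^i$ from each other and from $\Gamma$. Sum over these sets and over $i$, using neutrality. Their total contribution to $\cN[f]$ is $O(KM^{-1}\log n)\sup|f'|$. Their total logarithmic potential within distance $1$ of $\Gamma$ is $O(KM^{-1}\log^2n)=o(1)$. The displacements of the regular particles contribute $O(\varepsilon)\sup|f'|$ to $\cN[f]$. Thus (\ref{frozen}) holds whenever $\Gamma$ is empty.

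\textit{The weight of a core.} Let $\Gamma$ have $2k$ points, and let $\Gamma_+$ be its positive part. Remove the particles $\Gamma_+$ from $\cX$ and denote the rest by $\mathcal Y$. Let $\Gamma_-^*$ be any set with one point in each empty well of the core, and put $\cX'=\mathcal Y\cup\Gamma_-^*$. Define $\bar d(t)=d(t)e^{|t|-1}/|t|$ for $|t|\le1$, and $\bar d=d$ elsewhere. Then $\bar d\ge d$.

Consider a set with one point in every well. The product of the $d$-distances from any point to this set, omitting the nearest well, is comparable with $\varpi=\prod_{j\ne0}d(j)$, because $\varepsilon\log n\to0$. Using the bound for the potential of the removed sets, we get for $x\in\Gamma_+$ and $x^*\in\Gamma_-^*$
\[
\prod_{y\in\mathcal Y}d(x-y)\le\frac{C\varpi\,\vartheta_x}{\prod_{y\in\Gamma_-^*}\bar d(x-y)},\qquad
\prod_{y\in\mathcal Y}d(x^*-y)\ge\frac{c\,\varpi}{\prod_{y\in\Gamma_-^*\setminus\{x^*\}}d(x^*-y)}.
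\]
Here $\vartheta_x=\varepsilon$ if $x$ lies in a well, which then contains a regular particle, and $\vartheta_x=1$ otherwise. Since $\beta\ge2$, in both cases $\vartheta_x^\beta$ times the weight at $x$ is at most $\varepsilon^2$. Replacing the points of $\Gamma_-^*$ by the centers of their wells costs a factor $C^k$. So the ratio of the densities of $\cX$ and $\cX'$ is at most
\[
(C\varepsilon^2)^ke^{-\beta\mathcal H(\Gamma)/2},\qquad\mathcal H(\Gamma)=-\sum_{x,y\in\Gamma}q_xq_y\log\bar d(x-y),
\]
where $q_x=\pm1$ are the charges. The pair $(\cX',\Gamma)$ determines $\cX$, and $\Gamma_-^*$ ranges over a set of volume $(2\varepsilon)^k$. Averaging over $\Gamma_-^*$ and integrating, we obtain
\begin{equation}\label{peierls}
\Pb\{|\Gamma|=2k\}\le(C\varepsilon)^k\int e^{-\beta\mathcal H(\Gamma)/2}d\Gamma .
\end{equation}
The integral is over the neutral sets of $2k$ points without removable subsets. It uses the Lebesgue measure for positive charges and the counting measure for negative ones.

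\textit{Energy and entropy.} The gaps of $\Gamma$ longer than $t$ cut it into $t$-clusters. Let $\mathsf n_0(t)$ and $\mathsf n_1(t)$ be the numbers of neutral and of charged $t$-clusters. Both are zero if there is no such gap. Let $Q(s,t)$ be the charge of the periodic extension of $\Gamma$ in $(s,s+t]$. The Fourier transform of $\int_0^\infty t^{-2}(t-|x|)_+dt$ is $\pi/|p|$ for $p\ne0$, like that of $-\log|x|$. The part $t<1$ of this integral is $\log(\bar d(x)/d(x))$. Hence
\[
\mathcal H(\Gamma)=\int_1^\infty\frac{dt}{t^2}\int_0^nQ(s,t)^2ds\ge\int_1^n\mathsf n_1(t)\frac{dt}t .
\]
For the inequality, note that $Q^2\ge|Q|$ and that a window of length $t$ meets at most one $t$-cluster. The integral of $Q$ over the windows meeting a cluster is $t$ times its charge.

Let $g_i$, $1\le i\le2k$, be the gaps of $\Gamma$, and $\bar g_i=\max(g_i,1)$. Then $\sum\log\bar g_i=\int_1^n(\mathsf n_0+\mathsf n_1)dt/t$. Since $\beta\ge2$,
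\[
e^{-\beta\mathcal H(\Gamma)/2}\le\prod_i\bar g_i^{-1}\;\exp\int_1^n\mathsf n_0(t)\frac{dt}t .
\]
For each $t$ at most $2k/K$ clusters have more than $K$ points. A neutral cluster with at most $K$ points is not removable, so it is a $t$-cluster only for $t$ in an interval $[t_0,MKt_0]$. Over all $t$ there are at most $4k$ different clusters. Thus the exponential factor is at most $n^{2k/K}(MK)^{4k}$.

The set $\Gamma$ is determined by the point following its largest gap, by the charges, and by the other gaps. The largest gap is at least $n/2k$. Hence $\int\prod\bar g_i^{-1}d\Gamma\le(C\log n)^{2k}$. Substituting these bounds in (\ref{peierls}), we get for large $n$
\[
\Pb\{\Gamma\ne\emptyset\}\le\sum_{k\ge1}\big(C\varepsilon\,n^{2/K}(MK)^4\log^2n\big)^k\le n^{-\kappa/3}.
\]
This proves (\ref{frozen}). $\square$

\begin{thebibliography}{99}\small

\bibitem{ALOV} N. Anari, K. Liu, S. Oveis Gharan, C. Vinzant, Log-concave polynomials II: high-dimensional walks and an FPRAS for counting bases of a matroid. Ann. of Math. 199 (2024).

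\bibitem{BLS} F. Bekerman, T. Lebl\'e, S. Serfaty, CLT for fluctuations of $\beta$-ensembles with general potential. Electron. J. Probab. 23 (2018).

\bibitem{BG} G. Borot, A. Guionnet, Asymptotic expansion of matrix models in the multi-cut regime. Forum Math. Sigma 12 (2024).

\bibitem{BPS} A. Boutet de Monvel, L. Pastur, M. Shcherbina, On the statistical mechanics approach in the random matrix theory: integrated density of states. J. Stat. Phys. 79 (1995).

\bibitem{BH} P. Br\"and\'en, J. Huh, Lorentzian polynomials. Ann. of Math. 192 (2020).

\bibitem{BD} J. Breuer, M. Duits, Central limit theorems for biorthogonal ensembles and asymptotics of recurrence coefficients. J. Amer. Math. Soc. 30 (2017).

\bibitem{Bu} S. A. Bulgadaev, Phase diagram of a dissipative quantum system. JETP Lett. 39 (1984).

\bibitem{FS} J. Fr\"ohlich, T. Spencer, The phase transition in the one-dimensional Ising model with $1/r^2$ interaction energy. Comm. Math. Phys. 84 (1982).

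\bibitem{FZ} J. Fr\"ohlich, B. Zegarlinski, The phase transition in the discrete Gaussian chain with $1/r^2$ interaction energy. J. Stat. Phys. 63 (1991).

\bibitem{Ga} C. Garban, Invisibility of the integers for the discrete Gaussian chain via a Caffarelli--Silvestre extension of the discrete fractional Laplacian. arXiv:2312.04536.

\bibitem{Go} L. Golinskii, Schur flows and orthogonal polynomials on the unit circle. Sb. Math. 197 (2006).

\bibitem{Jo} K. Johansson, On fluctuations of eigenvalues of random Hermitian matrices. Duke Math. J. 91 (1998).

\bibitem{KF} C. L. Kane, M. P. A. Fisher, Transmission through barriers and resonant tunneling in an interacting one-dimensional electron gas. Phys. Rev. B 46 (1992).

\bibitem{KH} K. H. Kjaer, H. J. Hilhorst, The discrete Gaussian chain with $1/r^n$ interactions: exact results. J. Stat. Phys. 28 (1982).

\bibitem{LLW} G. Lambert, M. Ledoux, C. Webb, Quantitative normal approximation of linear statistics of $\beta$-ensembles. Ann. Probab. 47 (2019).

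\bibitem{MYG} K. A. Matveev, D. Yue, L. I. Glazman, Tunneling in one-dimensional non-Luttinger electron liquid. Phys. Rev. Lett. 71 (1993).

\bibitem{Mu} A. Murani et al., Absence of a dissipative quantum phase transition in Josephson junctions. Phys. Rev. X 10 (2020).

\bibitem{Pa} L. Pastur, Limiting laws of linear eigenvalue statistics for Hermitian matrix models. J. Math. Phys. 47 (2006).

\bibitem{Re} C. Remling, The absolutely continuous spectrum of Jacobi matrices. Ann. of Math. 174 (2011).

\bibitem{Sc} A. Schmid, Diffusion and localization in a dissipative quantum system. Phys. Rev. Lett. 51 (1983).

\bibitem{S11} M. Shcherbina, Orthogonal and symplectic matrix models: universality and other properties. Comm. Math. Phys. 307 (2011).

\bibitem{S13} M. Shcherbina, Fluctuations of linear eigenvalue statistics of $\beta$ matrix models in the multi-cut regime. J. Stat. Phys. 151 (2013).

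\bibitem{Si} B. Simon, Orthogonal Polynomials on the Unit Circle, Part 1. AMS, Providence, 2005.

\bibitem{SH} J. Slurink, H. J. Hilhorst, Roughening in the discrete Gaussian chain with inverse square interaction. Physica A 120 (1983).

\bibitem{Zh} A. Zhang, Almost-optimal CLT for G$\beta$E via Lorentzian polynomials. arXiv:2610.24211.

\end{thebibliography}

\end{document}
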